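\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Local times of Riemann's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the distribution of the values of Riemann's function $R(x)=\sum n^{-2}\sin (n^2x)$. We prove that $R$ has a \emph{local time} on every interval. More precisely, the image of Lebesgue measure under $R$ is equivalent to Lebesgue measure on the range, and its density belongs to $L^p$ for some $p>1$. We derive that almost every value of $R$ is attained on a set of Hausdorff dimension $1/4$. These statements remain true after the addition of any Lipschitz function, and they extend to primitives of modular forms of small weight. The proof follows an idea of Forni and Kanigowski. Up to a linear term, $R$ is one path of a cocycle which scales exactly under a renormalization flow and is analytic in a transverse direction, and the transverse regularity controls the measure of its sublevel sets.
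\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the distribution of the values of continuous functions which oscillate at all scales. Such a function is said to have a \emph{local time} if the image of Lebesgue measure under it is absolutely continuous. Brownian motion and many other random functions have local times, which are the main tool in the study of their level sets. In their survey \cite{GH}, D.~Geman and J.~Horowitz raised the problem of deciding which explicit functions, and in particular which Fourier series, have this property. We solve the problem for Riemann's function
$$
R(x)=\sum_{n\geq 1}\frac{\sin (n^2x)}{n^2}\,.
$$

The regularity of $R$ is well understood. G.~H.~Hardy \cite{Ha} proved that it has no derivative at irrational multiples of $\pi$, and J.~Gerver \cite{Ge} found points where it has one. J.~J.~Duistermaat \cite{Du} explained its self-similarity by the modularity of the theta function, and S.~Jaffard \cite{Ja} computed its H\"older exponent at every point. F.~Chamizo and A.~C\'ordoba \cite{CC} showed that its graph has box dimension $5/4$, and Chamizo \cite{Ch} studied the analogous integrals of other modular forms. More recent work concerns the associated plane curve \cite{Ec}, the $p$-variation \cite{Li}, and versions with independent random phases \cite{LLZ}. Oscillation bounds such as those of \cite{CC} imply that almost every level set of $R$ has dimension at most $1/4$. They do not exclude that $R$ maps a set of full measure into a set of measure zero. To our knowledge this question, and that of the dimension of the typical level set, were open.

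\smallskip
We prove that $R$ has a local time, that this local time is positive almost everywhere on the range and has some fractional smoothness in $L^1$, and that the bound $1/4$ is attained for almost every value. The results hold for $R+u$ with $u$ an arbitrary Lipschitz function. In particular, in \emph{every} non-vertical direction, almost every line which meets the graph of $R$ meets it in a set of dimension $1/4$.

\smallskip
Outside probability theory, local times have been studied for certain piecewise affine constructions by J.~Bertoin \cite{Be}, and level sets of prevalent H\"older functions by R.~Anttila, B.~B\'ar\'any and A.~K\"aenm\"aki \cite{ABK}. The difficulty with a single prescribed function is familiar from Bernoulli convolutions. Transversality gives absolute continuity for almost every member of a family \cite{PS}, but says nothing about a given member. Entropy methods \cite{HS} apply to a given measure, but they compute only its dimension, and a measure of dimension one may be singular. Absolute continuity of prescribed projections has lately been obtained for classes of self-similar and self-conformal measures by X.~Jin and T.~Sahlsten \cite{JS1}, \cite{JS2} and by A.~Algom, F.~Rodriguez Hertz and Z.~Wang \cite{ARW}. Those results concern conformal systems, whereas the graph of $R$ scales differently along the two axes.

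\smallskip
Our method comes from the work of G.~Forni and A.~Kanigowski \cite{FK} on decay of correlations for time-changes of Heisenberg nilflows. They needed to bound the measure of the sets where a H\"older cocycle is small. They observed that the cocycle, although rough along the flow, is \emph{analytic} along the stable leaves of the renormalization dynamics, so that estimates can be proved on those leaves and carried to all scales by exact scaling. Riemann's function is, up to a linear term, one path of a cocycle over a horocycle flow, of the kind introduced by A.~Bufetov and Forni \cite{BF}, and this cocycle is also analytic along stable leaves.

In \cite{FK} analyticity is combined with a Remez-type inequality, which gives sublevel estimates with an unspecified exponent. A local time requires the sharp exponent and a further gain. For this reason we study the cocycle together with its first transverse derivative. The main new step is to show that the derivative is not determined by the value of the cocycle. This fact is used twice. It provides the transversality which forces the sharp exponent. It also shows that points with nearly equal values split into polynomially many groups which move with different velocities along the stable leaf. These groups are orthogonal at high frequency, and this yields a power saving. A power saving is strong enough to pass from almost every path of the cocycle to every path.

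Several other ingredients are borrowed. The entropy formula of Section~\ref{sec:ent} is in the style of Ledrappier and Young \cite{LY} and of Feng and Hu \cite{FH}. The passage from one scale to many is a quantitative form of the local entropy averages of Hochman and Shmerkin \cite{HS}. The principle that full dimension and a small gain give absolute continuity is Shmerkin's \cite{Sh}. Orthogonality between pieces with different slopes is used in a similar way by Avila, Gou\"ezel and Tsujii \cite{AGT}. The density point argument for positivity is the one used for self-similar measures, for instance in \cite{JS2}.

\smallskip
Our exponents are not explicit, and we do not know whether the local time of $R$ is square integrable. We obtain no information on a prescribed level set, such as the set of zeros. The proof does not cover the series $\sum n^{-a}\sin(n^2x)$ with $a\neq 2$, since it uses that the operation of taking a primitive is local.

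\medskip
\paragraph{\it Outline of the paper.} Section~\ref{sec:def} contains the definitions and the two main theorems. The cocycle is constructed in Section~\ref{sec:coc}, and its transverse analyticity is proved in Section~\ref{sec:an}. Section~\ref{sec:dyn} collects what we need about the renormalization flow. In Section~\ref{sec:ent} we show that the cocycle does not determine its transverse derivative. In Section~\ref{sec:meas} we deduce sharp measure estimates for sublevel sets, and in Section~\ref{sec:sq} the power saving for almost every path. The main theorems are proved in Section~\ref{sec:proof}.

\section{Definitions}\label{sec:def}

We write $\lambda$ for Lebesgue measure on $\R$, and $\J_n$ for the partition of $[0,1]$ into dyadic intervals of length $2^{-n}$. Logarithms are in base $2$. The notation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on the modular form and on parameters which have been fixed.

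\subsection{Local times}
Let $f$ be a continuous real function on a compact interval $J$. If the \emph{occupation measure} $f_*(\lambda|_J)$ is absolutely continuous, its density is called the \emph{local time} of $f$ on $J$. We set $\mu[f]=f_*(\lambda|_{[0,1]})$.

Fix a Schwartz function $\psi$ such that $\hat\psi$ is supported in $\{1/2\leq|\xi|\leq2\}$ and $\sum_{j\in\Z}\hat\psi(2^{-j}\xi)=1$ for $\xi\neq0$. Let $\psi_T(y)=T\psi(Ty)$. Since $\|\psi_T'\|_1=T\|\psi'\|_1$, we have
\begin{equation}\label{eq:lip}
\|\psi_T*(\mu[f_1]-\mu[f_2])\|_1\lesssim T\sup_{[0,1]}|f_1-f_2|\,.
\end{equation}

\subsection{Modular forms}
Let $k>0$ be rational. A non-zero holomorphic function $F$ on the upper half-plane will be called a \emph{modular form of weight $k$} if, for some integer $q\geq1$ with $qk\in2\Z$, the power $F^q$ is a holomorphic modular form of weight $qk$ for a subgroup $\Gamma'$ of finite index in $SL(2,\Z)$. It is \emph{cuspidal} if $F^q$ is.

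\begin{definition}
The form $F$ is \emph{admissible} if $k<1$, or if $k<2$ and $F$ is cuspidal. In this case we set
$$
\kappa=1-k/2\in(0,1)\,,\qquad f_F(t)=\operatorname{Re}\int_0^tF(z)\,dz\quad(t\in\R)\,.
$$
\end{definition}

The integral is taken through the upper half-plane, and converges by Lemma~\ref{lem:coc}. The function $\theta(z)=\sum_{n\in\Z}e^{i\pi n^2z}$ is admissible of weight $1/2$, and
\begin{equation}\label{eq:riemann}
f_\theta(t)=t+\frac2\pi R(\pi t)\,.
\end{equation}

\subsection{Renormalization}
Let $G$ be the connected $q$-fold cover of $SL(2,\R)$. An element $g\in G$ is a matrix with bottom row $(c,d)$ together with a holomorphic $q$-th root of $cz+d$. Thus $(F|g)(z)=(cz+d)^{-k}F(gz)$ defines a right action of $G$. The preimage of $\Gamma'$ multiplies $F$ by $q$-th roots of unity, so it has a subgroup $\Gamma$ of finite index which fixes $F$. Let $\M=\Gamma\backslash G$, let $m$ be its invariant probability measure, and let $\E$ denote integration in $g$ with respect to $m$. We lift to $G$ the one-parameter groups
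$$
n_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
a_h=\begin{pmatrix}h^{1/2}&0\\0&h^{-1/2}\end{pmatrix},\qquad
\bar n_w=\begin{pmatrix}1&0\\w&1\end{pmatrix}.
$$
They satisfy $a_hn_t=n_{ht}a_h$ and $\bar n_wa_h=a_h\bar n_{wh}$. The \emph{renormalization flow} is $g\mapsto ga_h$, $h\to0$, and the orbits of $\bar n_w$ are its stable leaves. By the Howe--Moore theorem this flow is mixing. A standard consequence \cite{KM} is that, for $\varphi\in C_c(\M)$,
\begin{equation}\label{eq:equi}
\lim_{h\to0}\int_0^1\varphi(gn_ta_h)\,dt=\E\varphi\,,\quad\text{uniformly for $g$ in compact sets.}
\end{equation}

Let $\Delta(g)$ be the reciprocal of the length of the shortest non-zero vector in the lattice of row vectors $\Z^2g$. The function $\Delta$ on $\M$ is proper, integrable and bounded below by a positive constant. Moreover $\Delta(gg')$ is comparable to $\Delta(g)$ when $g'$ stays in a compact subset of $G$.

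\medskip
\noindent\textbf{Main results.}

\begin{theorem}\label{thm1}
There exist $p>1$ and $\sigma>0$ with the following property. Let $J$ be a compact interval of positive length, let $u:J\to\R$ be Lipschitz, and let $f=R+u$. Then:
\begin{enumerate}
\item[(a)] $f$ has a local time $L$ on $J$, with $L\in L^p(\R)$ and $\|L(\cdot+y)-L\|_1=O(|y|^\sigma)$;
\item[(b)] $L(y)>0$ for Lebesgue almost every $y\in f(J)$;
\item[(c)] for Lebesgue almost every $y\in f(J)$, the set $\{x\in J: f(x)=y\}$ has Hausdorff and box dimension $1/4$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
Let $F$ be an admissible modular form of weight $k$. There exist $p>1$ and $\sigma>0$ such that, for all $J$ and $u$ as above, the function $f=f_F+u$ satisfies {\rm(a)}, {\rm(b)} and {\rm(c)}, with $k/2$ in place of $1/4$.
\end{theorem}

\begin{remark}
{\rm Theorem~\ref{thm2} applies to all non-zero complex multiples of $\theta$, hence to every non-zero real linear projection of $\sum n^{-2}e^{in^2x}$. In Theorem~\ref{thm1} one cannot take $p\geq3$. Indeed $R(x)+x/2=\pi/2+O(|x-\pi|^{3/2})$, see \cite{Du}, so the occupation measure of this function on $[0,2\pi]$ gives mass at least $cr^{2/3}$ to the $r$-neighborhood of $\pi/2$ for small $r$.}
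\end{remark}

From now on an admissible form $F$ is fixed.

\section{Construction of the cocycle}\label{sec:coc}

For $g\in\M$ and $s\in\R$ we define
$$
X_g(s)=\operatorname{Re}\int_0^s(F|g)(z)\,dz\,,\qquad Y_g(s)=\int_0^sv\,dX_g(v)\,.
$$
Integrals of $C^1$ functions against $dX_g$ are defined by integration by parts. Note that $f_F=X_g$ when $g$ is the identity coset. We write $\mu_g=\mu[X_g]$. For an interval $J=[t,t+h]$ we write $g_J=gn_ta_h$. If $g$ has law $m$, then so does $g_J$.

\begin{lemma}\label{lem:coc}
The functions $X_g(s)$ and $Y_g(s)$ are well defined and continuous on $\M\times\R$, and
\begin{equation}\label{eq:sup}
|X_g(s)|+|Y_g(s)|\lesssim\Delta(g)\,,\quad\text{for } |s|\leq2\,.
\end{equation}
For $J=[t,t+h]$ and $t'=t+hs$ they have the scaling property
\begin{equation}\label{eq:scale}
\begin{aligned}
h^{\kappa}X_{g_J}(s)&=X_g(t')-X_g(t)\,,\\
h^{1+\kappa}Y_{g_J}(s)&=\int_t^{t'}(v-t)\,dX_g(v)=Y_g(t')-Y_g(t)-t\big(X_g(t')-X_g(t)\big)\,.
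\end{aligned}
\end{equation}
No $X_g$ is constant on an interval.
\end{lemma}

\begin{proof}
The function $g\mapsto|(F|g)(i)|$ is bounded by a multiple of $\Delta^k$, because $F^q$ is holomorphic at the cusps. It is bounded if $F$ is cuspidal. Its value at $gn_xa_y$ is $y^{k/2}|(F|g)(x+iy)|$. For bounded $x$ and $0<y\leq1$ we have $\Delta(gn_xa_y)\lesssim y^{-1/2}\Delta(g)$. Hence $|(F|g)(x+iy)|\lesssim\Delta(g)^ky^{-k}$ in general, and $|(F|g)(x+iy)|\lesssim y^{-k/2}$ in the cuspidal case. By admissibility one of these bounds is integrable in $y$. So the primitive of $F|g$ extends continuously to the real line, jointly in $g$, and \eqref{eq:sup} holds. Formula \eqref{eq:scale} follows from $(F|g_J)(z)=h^{k/2}(F|g)(t+hz)$.

If $X_g$ were constant on an interval, then $F|g$ would extend holomorphically across it by reflection. Thus $|(F|gn_ta_h)(i)|$ would tend to $0$ as $h\to0$, uniformly for $t$ in a subinterval. This contradicts \eqref{eq:equi}, since $F\neq0$.
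\end{proof}

\section{Analyticity of the cocycle}\label{sec:an}

The next lemma plays the role of the transverse formula in \cite[\S9]{FK}. For $0\leq t\leq2$ and $|w|<1/2$ let
$$
\pi_g(w,t)=\int_0^t(1-wv)^{-2\kappa}\,dX_g(v)\,,\qquad\tau_w(t)=\frac{t}{1-wt}\,.
$$

\begin{lemma}\label{lem:an}
The function $\pi_g(w,t)$ is holomorphic in $w$, and its $w$-derivatives are continuous in $(g,w,t)$. For real $|w|\leq1/4$ we have
\begin{gather}
\pi_g(w,t)=X_{g\bar n_w}(\tau_w(t))\,,\qquad\partial_w\pi_g(w,t)=2\kappa\,Y_{g\bar n_w}(\tau_w(t))\,,\label{eq:deform}\\
|\pi_g(w,t)-X_g(t)-2\kappa wY_g(t)|\lesssim w^2\Delta(g)\,.\label{eq:taylor}
\end{gather}
\end{lemma}

\begin{proof}
After integration by parts, $w$ appears only in a holomorphic kernel applied to the continuous function $X_g$. This gives the first assertion, and \eqref{eq:taylor} follows by Taylor's formula and \eqref{eq:sup}. The substitution $z=\tau_w(v)$ gives
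$$
\int_0^{\tau_w(t)}(1+wz)^{-k}(F|g)\Big(\frac z{1+wz}\Big)dz=\int_0^t(1-wv)^{k-2}(F|g)(v)\,dv\,.
$$
We integrate by parts, move the path to the real line, where the kernel is real, and take real parts. Since $k-2=-2\kappa$, this proves the first identity in \eqref{eq:deform}. The second follows from it, because $\partial_w(1-wv)^{-2\kappa}=2\kappa\,\tau_w(v)(1-wv)^{-2\kappa}$.
\end{proof}

\begin{corollary}\label{cor:an}
For $T\geq1$ and real $|w|\leq1/4$ we have
\begin{align}
\|\psi_T*(\mu_{g\bar n_w}-\mu[X_g+2\kappa wY_g])\|_1&\lesssim|w|+Tw^2\Delta(g)\,,\label{eq:second}\\
\|\psi_T*(\mu_{g\bar n_w}-\mu_g)\|_1&\lesssim T|w|\Delta(g)\,.\label{eq:first}
\end{align}
\end{corollary}

\begin{proof}
The measure $\mu_{g\bar n_w}$ is the image under $\pi_g(w,\cdot)$ of the measure $\tau_w'(t)\,dt$ on $[0,1/(1+w)]$. The latter differs from $\lambda|_{[0,1]}$ by $O(|w|)$ in total variation. Both bounds now follow from \eqref{eq:lip}, \eqref{eq:taylor} and \eqref{eq:sup}.
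\end{proof}

\section{Renormalization dynamics}\label{sec:dyn}

\begin{lemma}\label{lem:box}
Let $\K\subset\M$ be compact. For all $g\in\K$, all $h_0>0$ and all measurable $\Phi\geq0$ we have
$$
\int_0^1\int_{-1}^1\int_{h_0}^{2h_0}\Phi(gn_ta_h\bar n_{wh})\,\frac{dh}h\,dw\,dt\leq C_\K\,\E\Phi\,.
$$
\end{lemma}

\begin{proof}
The argument of $\Phi$ is $gn_t\bar n_wa_ra_{h_0}$, with $r=h/h_0\in[1,2]$. The parameters $(t,w,r)$ are smooth coordinates near a fixed compact box in $G$. So the image of their measure under $(t,w,r)\mapsto gn_t\bar n_wa_r$ is at most $C_\K m$. Finally $m$ is invariant under $a_{h_0}$.
\end{proof}

The following large deviation bound is of a standard type. We include a proof, which uses the height inequality of Eskin, Margulis and Mozes \cite{EMM}.

\begin{lemma}\label{lem:LD}
Let $b$ be a sufficiently large integer. For all $\varphi\in C_c(\M)$ and $\eps>0$ there exist $c,C>0$ such that, for all $N\geq1$,
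$$
m\Big\{g:\Big|\frac1N\sum_{0\leq j<N}\varphi(ga_{b^{-j}})-\E\varphi\Big|>\eps\Big\}\leq Ce^{-cN}\,.
$$
\end{lemma}

\begin{proof}
Choose $(g,t)\in\M\times[0,1]$ with law $m\otimes\lambda$, so that $gn_t$ has law $m$. Let $t_j=b^{-j}\lfloor b^jt\rfloor$ and $g_j=gn_{t_j}a_{b^{-j}}$, and let $\F_j$ be the $\sigma$-algebra generated by $(g,t_j)$. Then $g_{j+1}=g_jn_{d/b}a_{1/b}$, where $d$ is uniform in $\{0,\dots,b-1\}$ and independent of $\F_j$.

We first bound the time spent near the cusps. For $v=(v_1,v_2)\neq0$,
$$
\int_0^1|vn_sa_{1/b}|^{-1/2}ds\leq b^{-1/4}\int_0^1|v_1s+v_2|^{-1/2}ds\lesssim b^{-1/4}|v|^{-1/2}\,,
$$
with an absolute constant. Rounding $s$ to a multiple of $1/b$ changes the first integrand by a bounded factor. If $\Delta(g_j)$ is large in terms of $b$, a shortest vector remains shortest after one step. Hence, for $b$ large, $V=\Delta^{1/2}$ satisfies
$$
\E[V(g_{j+1})\,|\,\F_j]\leq\tfrac14V(g_j)+B
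$$
for some $B=B(b)$. Choose $A\geq1$ with $1+B/A<2^{\eps}$. Let $\K=\{V\leq4B+2A\}$, and let $r_N$ be the number of $j<N$ with $g_j\notin\K$. One step multiplies $V+A$ on average by at most $1+B/A$, and by at most $1/2$ outside $\K$. Therefore $(V(g_N)+A)\,2^{r_N}(1+B/A)^{-N}$ is a supermartingale, and the event $r_N>\eps N$ has exponentially small probability.

Let $\varphi_j=\varphi(gn_ta_{b^{-j}})$. By uniform continuity and \eqref{eq:equi} there is $l$ such that, for $j\geq l$,
$$
|\varphi_j-\E[\varphi_j|\F_{j+l}]|\leq\eps\,,\qquad\text{and}\qquad|\E[\varphi_j|\F_{j-l}]-\E\varphi|\leq\eps\ \text{ if } g_{j-l}\in\K\,.
$$
Along each residue class modulo $2l$, the variables $\E[\varphi_j|\F_{j+l}]-\E[\varphi_j|\F_{j-l}]$ are bounded martingale differences. By Azuma's inequality their sum over $l\leq j<N$ is at most $\eps N$ in modulus, outside an event of exponentially small probability. Outside both events we get $\sum_{j<N}\varphi_j=N\E\varphi+O_\varphi(\eps N+l)$. Since $\eps$ is arbitrary, the lemma follows.
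\end{proof}

\section{Entropy bounds}\label{sec:ent}

In this section $X=X_g$ and $Y=Y_g$ are viewed, for fixed $g$, as random variables on $([0,1],\lambda)$. We write $H$ for entropy and $I$ for mutual information. Put $Z^0=X$ and $Z^1=(X,Y)$, with the maximum norm on $\R^2$. Let $[Z^i]_r$ be the partition of $[0,1]$ according to the cell of the grid of mesh $r$ which contains $Z^i(t)$. Define
$$
\eta_i=\E H(\J_1\,|\,Z^i)\,,\qquad\alpha=\alpha_0=\frac{1-\eta_0}\kappa\,,\qquad\alpha_1=\alpha+\frac{\eta_0-\eta_1}{1+\kappa}\,.
$$
Clearly $0\leq\eta_1\leq\eta_0\leq1$. By \eqref{eq:scale}, the restriction of $Z^i_g$ to an interval $J$ is, after rescaling $J$ to $[0,1]$, an invertible affine image of $Z^i_{g_J}$. The chain rule and the invariance of $m$ therefore give
\begin{equation}\label{eq:chain}
\E H(\J_n\,|\,Z^i)=\sum_{j<n}\E H(\J_{j+1}\,|\,\J_j,Z^i)=n\eta_i\,.
\end{equation}

\begin{lemma}\label{lem:ent}
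Let $r_n=2^{-n\kappa}$. As $n\to\infty$ and $r\to0$ we have
\begin{gather}
\E I(\J_n;[Z^i]_{r_n})\geq n\kappa\alpha_i-o(n)\,,\quad i=0,1\,,\label{eq:inf}\\
\E H([X]_{r_n}\,|\,\J_n)=O(1)\,,\qquad\E H([X]_r)=(\alpha+o(1))\log(1/r)\,.\label{eq:dim}
\end{gather}
Moreover $0<\alpha\leq1$, and in particular $\eta_0>0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. The number $\eta_i$ is the infimum of
$$
-\E\int_0^{1/2}\log P(g,Z^i_g(t))\,dt-\E\int_{1/2}^1\log\big(1-P(g,Z^i_g(t))\big)\,dt
$$
over measurable functions $P$ with values in $(0,1)$. By approximation we may use only continuous $P$ equal to $1/2$ outside a compact set. For such $P$ both logarithms are uniformly continuous. Hence there is $r(\eps)>0$ such that $\E H(\J_1|\mathcal Q_g)\leq\eta_i+\eps$ for every measurable family of finite partitions $\mathcal Q_g$ on whose atoms $Z^i_g$ oscillates by at most $r(\eps)$. To see this, replace $Z_g^i$ on each atom by one of its values there.

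Now write $H(\J_n|[Z^i]_{r_n})=\sum_{j<n}H(\J_{j+1}|\J_j,[Z^i]_{r_n})$, and rescale each $J\in\J_j$ to $[0,1]$. By \eqref{eq:scale}, on the rescaled atoms $X_{g_J}$ oscillates by at most $2^{(j-n)\kappa}$. If $i=1$, then also $Y_{g_J}$ oscillates by at most $2\cdot2^{j(1+\kappa)-n\kappa}$. So, with $O_\eps(1)$ exceptions, the $j$-th term has expectation at most $\eta_i+\eps$ when $j<n\kappa/(1+\kappa)$, and at most $\eta_0+\eps$ otherwise. All terms are at most $1$. Since $H(\J_n)=n$, this proves \eqref{eq:inf}.

On $J\in\J_n$ the function $X$ meets $O(\Delta(g_J))$ cells of mesh $r_n$. This gives the first part of \eqref{eq:dim}. Thus $\E H([X]_{r_n})=\E I(\J_n;[X]_{r_n})+O(1)$. The last expectation is at most $\E I(\J_n;X)=n\kappa\alpha$ by \eqref{eq:chain}. Together with \eqref{eq:inf} this gives the second part for $r=r_n$, and hence for all $r$.

By \eqref{eq:sup} and \eqref{eq:dim} we have $\alpha\leq1$, that is, $\eta_0\geq1-\kappa$. If $\alpha=0$, then by \eqref{eq:chain}, for almost every $g$, the variable $X$ is independent of every $\J_n$. It is then constant, contrary to Lemma~\ref{lem:coc}.
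\end{proof}

Let $\ell_{g,z}$ denote the conditional law of $t\in[0,1]$ given $X_g(t)=z$.

\begin{lemma}\label{lem:atoms}
For almost every $g$ and $\mu_g$-almost every $z$, the measure $\ell_{g,z}$ has no atoms.
\end{lemma}

\begin{proof}
Let $A_g$ be the set of $t$ which are atoms of $\ell_{g,X_g(t)}$, and let $\omega(g)=\lambda(A_g)$. The conditional measures for a subinterval are normalized restrictions of those for $[0,1]$. Hence $\omega(g_J)=\lambda(A_g\cap J)/|J|$. By the Lebesgue density theorem, $\sum_{J\in\J_n}|J|\,\omega(g_J)(1-\omega(g_J))$ tends to $0$. Its expectation equals $\E\,\omega(1-\omega)$ for every $n$. So $\omega\in\{0,1\}$ almost surely, and then $\omega(ga_{1/2})=\omega(g)$. By ergodicity $\omega$ is almost surely constant. If $\omega=1$, the conditional measures are purely atomic, so that $\E H(\J_n|X)=o(n)$ by bounded convergence. This contradicts \eqref{eq:chain}, since $\eta_0>0$.
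\end{proof}

The next lemma is the key step. If the value of $X$ determined that of $Y$, then two points of a level set would carry too much information about the level.

\begin{lemma}\label{lem:key}
We have $\eta_1<\eta_0$, and hence $\alpha_1>\alpha$.
\end{lemma}

\begin{proof}
Suppose that $\eta_1=\eta_0$. By \eqref{eq:chain}, for almost every $g$ the variable $Y$ is conditionally independent of every $\J_n$ given $X$. As these partitions generate the Borel sets, $Y$ is almost everywhere equal to a function of $X$.

Given $g$, choose $z$ with law $\mu_g$, and then choose $t,t'$ independently with law $\ell_{g,z}$. Each of $t,t'$ is uniform on $[0,1]$. Almost surely $X(t)=X(t')=z$ and $Y(t)=Y(t')$, while $t\neq t'$ by Lemma~\ref{lem:atoms}. Let $J,J'\in\J_n$ contain $t,t'$. Let $Q$ and $Q^*$ be the cells of $z$ of mesh $2^{-n\kappa}$ and $2^{-n(1+\kappa)}$. By \eqref{eq:dim},
$$
\E I(J;J')\geq\E\big[H(Q)-H(Q|J)-H(Q|J')\big]=n\kappa\alpha-o(n)\,.
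$$
By conditional independence and \eqref{eq:chain} it follows that
\begin{equation}\label{eq:pair}
\E I(z;(J,J'))=2n-\E I(J;J')-2n\eta_0\leq n\kappa\alpha+o(n)\,.
\end{equation}

Let $x,x'$ be the left endpoints of $J,J'$. By \eqref{eq:scale} and \eqref{eq:sup},
$$
Y(t)=Y(x)+x\,(z-X(x))+O\big(2^{-n(1+\kappa)}\Delta(g_J)\big)\,,
$$
and similarly for $t'$. Subtracting, we find that $(x-x')z$ equals a function of $(g,J,J')$, up to an error $O(2^{-n(1+\kappa)}(\Delta(g_J)+\Delta(g_{J'})))$. The points $g_J$ and $g_{J'}$ have law $m$, and $|x-x'|\to|t-t'|>0$. So for every $\eps>0$ and all large $n$, with probability at least $1-\eps$ the cell $Q^*$ belongs to a list of $O_\eps(1)$ cells determined by $(g,J,J')$. In all cases $Q$ leaves at most $2^n+1$ possibilities for $Q^*$, and $\E H(Q|J)=O(1)$. Hence $\E H(Q^*|J,J')\leq\eps n+O_\eps(1)$. With \eqref{eq:dim} and \eqref{eq:pair} this gives
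$$
n(1+\kappa)\alpha-o(n)=\E H(Q^*)\leq\E I(z;(J,J'))+\E H(Q^*|J,J')\leq n\kappa\alpha+o(n)\,.
$$
Thus $\alpha=0$, which contradicts Lemma~\ref{lem:ent}.
\end{proof}

\section{Measure estimates}\label{sec:meas}

We first turn \eqref{eq:inf} into a sublevel estimate at one scale.

\begin{lemma}\label{lem:one}
For every $\eps>0$ there is $D\geq1$ such that the following holds for all large $n$, with $h=2^{-n}$ and $\rho=Dh^\kappa$. For $i=0,1$ there is a non-negative $\varphi_i\in C_c(\M)$ such that $\E\varphi_i\geq n(\kappa\alpha_i-\eps)$ and, whenever $\varphi_i(g)>0$,
\begin{equation}\label{eq:one}
\sup_{|s|\leq h}|X_g(s)|<\rho\,,\qquad v_i(g):=\lambda\{s\in[-1,1]:|Z^i_g(s)|\leq4\rho\}\leq2^{-\varphi_i(g)}\,.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\eps<1/2$. By scaling, the measure of the open set $U\subset\M$ defined by the first inequality depends only on $D$. Choose $D$ so that $m(U)\geq1-\eps$. The function $v_i$ is upper semicontinuous, so
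$$
\Phi_i=\mathbf 1_U\cdot\min\{n,\log^+(1/v_i)\}
$$
is lower semicontinuous. It is enough to show that $\E\Phi_i\geq n(\kappa\alpha_i-4\eps)$ for large $n$. We can then approximate $\Phi_i$ from below by functions in $C_c(\M)$ and rename $\eps$.

Let $Q(t)$ be the atom of $[Z^i]_{r_n}$ containing $t$, and let
$$
\beta(t)=\lambda\{t'\in[0,1]:|Z^i_g(t')-Z^i_g(t)|\leq8\rho\}\,.
$$
For $J\in\J_n$, the ratio $\lambda(J\cap Q)/(\lambda(J)\lambda(Q))$ is at most $\min\{2^n,1/\lambda(Q)\}$. Also $\int_0^1\beta(t)/\lambda(Q(t))\,dt=O_D(1)$, since each cell has $O_D(1)$ cells within distance $8\rho$. Therefore
$$
I(\J_n;[Z^i]_{r_n})\leq\int_0^1\min\{n,-\log\beta(t)\}\,dt+O_D(1)\,.
$$
For $t\in[\eps,1-\eps]$, formula \eqref{eq:scale} gives $v_i(gn_ta_\eps)\leq\beta(t)/\eps$. The other values of $t$ contribute at most $2\eps n$ to the integral. By the invariance of $m$ we obtain $\E I(\J_n;[Z^i]_{r_n})\leq\E\Phi_i+3\eps n+O_\eps(1)$, and \eqref{eq:inf} completes the proof.
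\end{proof}

By Lemma~\ref{lem:key} the following number is positive:
$$
\gamma=\frac{\kappa\,(\alpha_1-\alpha)}{4(1+\kappa)}\,.
$$

\begin{lemma}\label{lem:many}
For every $\eps>0$ there are $c,C>0$ with the following property. For each $\delta\in(0,1)$ there is a measurable family of sets $E_g\subset[0,1]$, with $\E\lambda([0,1]\setminus E_g)\leq C\delta^c$, such that for every $g$ and every Borel set $S\subset E_g$:
\begin{enumerate}
\item[(i)] if $\osc_SX_g\leq\delta$, then $\lambda(S)\leq C\delta^{\alpha-\eps}$;
\item[(ii)] if $\osc_SX_g\leq\delta$ and $\osc_SY_g\leq\delta^{1/4}$, then $\lambda(S)\leq C\delta^{\alpha+\gamma-\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct one family for each statement, and intersect the two. Apply Lemma~\ref{lem:one} with $\eps'=\kappa\eps/3$. Fix $n\geq1/\eps'$ so large that Lemma~\ref{lem:LD} also applies to $b=2^n=1/h$. We may assume that $\delta$ is small. Let $N$ be the largest integer with $\delta\leq h^{N\kappa}$. In case (i) let $l=0$. In case (ii) let $l$ be the largest integer with $\delta^{1/4}\leq h^{l(1+\kappa)}$; then both $l$ and $N-l$ are comparable to $\log(1/\delta)$. Put $i(j)=1$ for $j<l$ and $i(j)=0$ for $j\geq l$, and let
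$$
\phi_j(t)=\varphi_{i(j)}(gn_ta_{h^j})\,.
$$
Let $E_g$ be the set of $t\in[0,1]$ such that
\begin{equation}\label{eq:good}
\sum_{0\leq j<N}\phi_j(t)\geq n\kappa\big(\alpha N+(\alpha_1-\alpha)l\big)-2\eps'nN\,.
\end{equation}
Lemma~\ref{lem:LD}, applied to the ranges $j<l$ and $l\leq j<N$, gives the required bound on the complement.

Fix $g$ and $S$. We call the elements of $\J_{nj}$ intervals of level $j$. Let $S_j=\{t\in S:\phi_j(t)>0\}$, and let $A_j$ be the union of the intervals of level $j+1$ which meet $S_j$. Let $p_j(t)$ be the proportion occupied by $A_j$ in the interval of level $j$ containing $t$. We claim that
\begin{equation}\label{eq:claim}
p_j(t)\leq2^{-\phi_j(t)}\,,\quad\text{for } t\in S_j\,,\ j<N\,.
\end{equation}
Let $x\in A_j$ lie in the same interval of level $j$ as $t$. Choose $t'\in S_j$ in the same interval of level $j+1$ as $x$. By the first part of \eqref{eq:one}, we have $|X_g(v)-X_g(t')|\leq\rho h^{j\kappa}$ for all $v$ between $t'$ and $x$. Since $\delta\leq\rho h^{j\kappa}$, it follows that $|X_g(x)-X_g(t)|\leq2\rho h^{j\kappa}$. If $j<l$, we also write
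$$
\int_t^x(v-t)\,dX_g=\int_t^{t'}(v-t)\,dX_g+\int_{t'}^x(v-t')\,dX_g+(t'-t)\big(X_g(x)-X_g(t')\big)\,.
$$
By \eqref{eq:scale} the first term has modulus at most $\delta^{1/4}+\delta\leq2\rho h^{j(1+\kappa)}$. Each of the other two has modulus at most $\rho h^{j(1+\kappa)}$; for the second we integrate by parts and use $h\leq1/2$. Thus $s=(x-t)/h^j$ belongs to the set whose measure is $v_{i(j)}(gn_ta_{h^j})$. The claim follows from the second part of \eqref{eq:one}.

Let $\xi_j=\frac12(1+\mathbf 1_{A_j}/p_j)$, with $0/0=0$. This function is constant on intervals of level $j+1$, and its mean on each interval of level $j$ is at most $1$. Hence $\int_0^1\prod_{j<N}\xi_j\,dt\leq1$. On $S$ we have $\xi_j\geq2^{\phi_j-1}$, by \eqref{eq:claim} if $\phi_j>0$ and trivially otherwise. Since $N\leq\eps'nN$, formula \eqref{eq:good} gives
$$
\lambda(S)\leq h^{\kappa\alpha N+\kappa(\alpha_1-\alpha)l-3\eps'N}\,.
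$$
By the choice of $N$ and $l$, this is the stated bound in each case.
\end{proof}

We now use the stable leaves to determine $\alpha$. The transversality computation is that of \cite{PS}.

\begin{lemma}\label{lem:alpha}
We have $\alpha=1$.
\end{lemma}

\begin{proof}
We first show that $\mu_g$ has a non-zero absolutely continuous part for a set of $g$ of positive measure. By Lemma~\ref{lem:key}, with positive probability $Y_g$ is not almost everywhere a function of $X_g$ on $[0,1]$. By scaling, the same is true on $[0,\tau_w(1)]$. By \eqref{eq:deform} and the invariance of $m$, there is thus a set of $(g,w)\in\M\times(-1/4,1/4)$ of positive measure for which $\partial_w\pi_g(w,\cdot)$ is not almost everywhere a function of $\pi_g(w,\cdot)$ on $[0,1]$.

For such a pair and a set of levels $z$ of positive measure, the conditional law of $t$ given $\pi_g(w,t)=z$ has two points in its support where $\partial_w\pi_g$ takes different values. By continuity and countability, there are intervals $J_1,J_2\subset[0,1]$ and $W\subset(-1/4,1/4)$ with rational endpoints, with $w\in W$, and a rational $c>0$, with two properties. First, the occupation measures $\nu_{1,w}$, $\nu_{2,w}$ of $\pi_g(w,\cdot)$ on $J_1$, $J_2$ are not mutually singular. Second,
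\begin{equation}\label{eq:trans}
|\partial_w\pi_g(w',t_1)-\partial_w\pi_g(w',t_2)|\geq c\,,\quad\text{for } (w',t_1,t_2)\in W\times J_1\times J_2\,.
\end{equation}
Passing to a subset of positive measure, we may assume that $J_1,J_2,W,c$ do not depend on $(g,w)$.

Fix $g$ satisfying \eqref{eq:trans}, and let $\nu_w$ be the minimum of the measures $\nu_{1,w}$ and $\nu_{2,w}$. For each $(t_1,t_2)\in J_1\times J_2$, the set of $w\in W$ with $|\pi_g(w,t_1)-\pi_g(w,t_2)|\leq r$ has measure at most $2r/c$. By the theorems of Fubini and Fatou,
$$
\int_W\int\liminf_{r\to0}\frac{\nu_w([z-r,z+r])}{2r}\,d\nu_w(z)\,dw\leq\frac1c\,.
$$
A measure whose lower density is finite almost everywhere, with respect to itself, is absolutely continuous \cite[Theorem 2.12]{Ma}. So $\mu[\pi_g(w,\cdot)]$ has a non-zero absolutely continuous part for a set of $(g,w)$ of positive measure. This measure is equivalent to a dilate of $\mu_{g'}$, where $g'=g\bar n_wa_{\tau_w(1)}$. Our first assertion follows from the invariance of $m$.

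Let $d_\delta(g,t)=\log\lambda(Q)/\log\delta\geq0$, where $Q$ is the atom of $[X_g]_\delta$ containing $t$. At most $\delta^{-\alpha+2\eps}$ atoms have measure larger than $\delta^{\alpha-2\eps}$. By Lemma~\ref{lem:many}(i), their union has expected measure $O(\delta^c+\delta^\eps)$. Hence $d_\delta\geq\alpha-2\eps$ with probability tending to $1$, for every $\eps>0$. The mean of $d_\delta$ tends to $\alpha$ by \eqref{eq:dim}, so $d_\delta\to\alpha$ in probability. On the other hand, by the first assertion and the Lebesgue differentiation theorem, $d_\delta\to1$ on a set of $(g,t)$ of positive measure.
\end{proof}

\section{Square mean bounds}\label{sec:sq}

Since $\alpha=1$, the exponent in Lemma~\ref{lem:many}(ii) can be taken larger than $1$. We combine this gain with orthogonality along a short arc of stable leaf.

\begin{lemma}\label{lem:sq}
There is $c_0>0$ such that $\E\|\psi_T*\mu_g\|_1\lesssim T^{-c_0}$ for all $T\geq1$.
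\end{lemma}

\begin{proof}
We may assume that $T$ is large. Let $E_g$ be given by Lemma~\ref{lem:many} with $\delta=1/T$ and $\eps=\gamma/2$. Put
$$
w_0=T^{-2/3}\,,\qquad r=(\kappa w_0T)^{-1}\leq\delta^{1/4}\,.
$$
Fix $g$. For $j\in\Z$ let $S_j=\{t\in E_g: jr\leq Y_g(t)<(j+1)r\}$. For $w\in\R$ let $\nu^j_w$ be the image of $\lambda|_{S_j}$ under $X_g+2\kappa wY_g$, and let $\nu_w=\sum_j\nu^j_w$.

Choose a Schwartz function $\chi\geq0$ such that $\chi\geq1$ on $[-1,1]$ and $\hat\chi$ is supported in $(-1,1)$. Then
\begin{multline*}
\int_\R\chi\Big(\frac w{w_0}\Big)\hat\nu^j_w(\xi)\,\overline{\hat\nu^{j'}_w(\xi)}\,\frac{dw}{w_0}\\
=\int_{S_j}\int_{S_{j'}}e^{-2\pi i\xi(X_g(t)-X_g(t'))}\,\hat\chi\big(2\kappa w_0\xi\,(Y_g(t)-Y_g(t'))\big)\,dt'\,dt\,.
\end{multline*}
By the choice of $r$ this vanishes when $|\xi|\geq T/2$ and $|j-j'|\geq2$. By Plancherel's theorem,
\begin{equation}\label{eq:orth}
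\int_\R\chi\Big(\frac w{w_0}\Big)\|\psi_T*\nu_w\|_2^2\,\frac{dw}{w_0}\leq3\sum_j\int_\R\chi\Big(\frac w{w_0}\Big)\|\psi_T*\nu^j_w\|_2^2\,\frac{dw}{w_0}\,.
\end{equation}

Let $B$ be an interval of length $1/T$. If $t\in S_j$ and $X_g(t)+2\kappa wY_g(t)\in B$, then $X_g(t)$ lies in a fixed interval of length $(1+2|w|/w_0)/T$. Lemmas~\ref{lem:many}(ii) and~\ref{lem:alpha} give $\nu^j_w(B)\lesssim(1+|w|/w_0)T^{-1-\gamma/2}$. Therefore
$$
\|\psi_T*\nu^j_w\|_2^2\leq\|\psi_T*\nu^j_w\|_\infty\|\psi_T*\nu^j_w\|_1\lesssim(1+|w|/w_0)\,T^{-\gamma/2}\lambda(S_j)\,.
$$
Thus \eqref{eq:orth} is $O(T^{-\gamma/2})$, uniformly in $g$.

For $|w|\leq w_0$ the measure $\nu_w$ is supported in an interval of length $O(\Delta(g))$. By the Cauchy--Schwarz inequality and the decay of $\psi$, we have $\|\psi_T*\nu_w\|_1\lesssim\Delta(g)^{1/2}\|\psi_T*\nu_w\|_2+T^{-1}$. Using \eqref{eq:second} we conclude that
$$
\frac1{2w_0}\int_{-w_0}^{w_0}\|\psi_T*\mu_{g\bar n_w}\|_1\,dw\lesssim\big(T^{-1/3}+T^{-\gamma/4}\big)\Delta(g)+\lambda([0,1]\setminus E_g)\,.
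$$
By the invariance of $m$, the expectation of the left side is $\E\|\psi_T*\mu_g\|_1$. That of the right side is bounded by a negative power of $T$.
\end{proof}

\begin{corollary}\label{cor:B}
There is $\sigma_0\in(0,1)$ such that the function
$$
\Psi(g)=\Delta(g)+\sup_{T\geq1}T^{\sigma_0}\|\psi_T*\mu_g\|_1
$$
is integrable on $\M$.
\end{corollary}

\begin{proof}
We have $\psi_T=\psi_T*\sum_{|j-\log T|\leq2}\psi_{2^j}$. So the supremum is bounded by a multiple of $\sum_{j\geq-2}2^{j\sigma_0}\|\psi_{2^j}*\mu_g\|_1$, which is integrable if $\sigma_0<c_0$.
\end{proof}

\section{Local times. Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}

It remains to pass from almost every $g$ to every $g$. For a function $f$ and an interval $J=[t,t+h]$ let
$$
f_J(s)=h^{-\kappa}\big(f(t+hs)-f(t)\big)\,.
$$
If $f=X_g+u$ and $u$ has Lipschitz constant $A$, then $f_J=X_{g_J}+u_J$, and $u_J$ has Lipschitz constant $Ah^{1-\kappa}$. Put
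$$
\vartheta=\frac{1-\kappa}{1+\kappa}\,,\qquad\sigma=\vartheta\sigma_0\,,
$$
and fix $p>1$ with $1-1/p<\sigma$.

\begin{lemma}\label{lem:every}
Let $\K\subset\M$ be compact and let $A>0$. There is $C>0$ such that, for all $g\in\K$, all $A$-Lipschitz $u:\R\to\R$, all $n\geq0$ and all $T\geq1$, the function $f=X_g+u$ satisfies
\begin{equation}\label{eq:every}
\sum_{J\in\J_n}|J|\,\|\psi_T*\mu[f_J]\|_1\leq CT^{-\sigma}\,.
\end{equation}
Each measure $\mu[f_J]$ has a density $L_J$, and
\begin{equation}\label{eq:Lp}
\sum_{J\in\J_n}|J|\,\|L_J\|_p\leq C\,,\qquad\sum_{J\in\J_n}|J|\,\sup_{[0,1]}|f_J|\leq C\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<h\leq1/4$, $|w|\leq1$ and $T'\geq1$. We remove the Lipschitz part by \eqref{eq:lip}, and move a distance $wh$ along the stable leaf by \eqref{eq:first}. This gives
\begin{equation}\label{eq:move}
\|\psi_{T'}*\mu[f_{[t,t+h]}]\|_1\lesssim\big((T')^{-\sigma_0}+T'h^{1-\kappa}\big)\,\Psi(gn_ta_h\bar n_{wh})\,.
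\end{equation}

For $0<r<1$, the average over $x\in[0,1]$ of the uniform probability measures on $[x,x+r]$ differs from $\lambda|_{[0,1]}$ by $O(r)$ in total variation. We take images under $f_J$ and rescale, to obtain
$$
\|\psi_T*\mu[f_J]\|_1\leq O(r)+\frac1{|J|}\int_J\|\psi_{Tr^\kappa}*\mu[f_{[t,t+r|J|]}]\|_1\,dt\,.
$$
In proving \eqref{eq:every} we may assume that $T$ is large. Let $r\in[r_0,2r_0]$, where $r_0=T^{-2/(1+\kappa)}$. Then $T'=Tr^\kappa$ is comparable to $T^\vartheta$. For $h=r2^{-n}$ we have $T'h^{1-\kappa}\lesssim T^{-\vartheta}$. By \eqref{eq:move}, the left side of \eqref{eq:every} is therefore bounded by a multiple of
$$
r_0+T^{-\sigma}\int_0^1\Psi(gn_ta_h\bar n_{wh})\,dt\,.
$$
This holds for all $r\in[r_0,2r_0]$ and all $|w|\leq1$. We average in these two parameters. Lemma~\ref{lem:box} and Corollary~\ref{cor:B} then give \eqref{eq:every}.

Bernstein's inequality gives $\|\psi_T*\mu\|_p\lesssim T^{1-1/p}\|\psi_T*\mu\|_1$ for every probability measure $\mu$, and the low frequency part of $\mu$ is bounded in $L^p$. So by \eqref{eq:every} the Littlewood--Paley series of each $\mu[f_J]$ converges in $L^p$, and the first bound in \eqref{eq:Lp} holds. Finally, by \eqref{eq:sup}, we have $\sup_{[0,1]}|f_J|\lesssim\Delta(g_J)\lesssim\Delta(gn_ta_h\bar n_{wh})$ for $t\in J$, $h\in[|J|,2|J|]$ and $|w|\leq1$. The second bound follows from Lemma~\ref{lem:box}.
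\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By \eqref{eq:riemann}, Theorem~\ref{thm1} is the case $F=\theta$ of Theorem~\ref{thm2}. To prove the latter we extend $u$ to a Lipschitz function on $\R$ and replace $f$ by $f_J$. So it suffices to treat $f=X_g+u$ on $[0,1]$, where $g\in\M$ is arbitrary and $u$ is $A$-Lipschitz.

\smallskip
(a) Lemma~\ref{lem:every} with $n=0$ shows that the local time $L$ exists and belongs to $L^p$. By \eqref{eq:every} and Bernstein's inequality, for $|y|\leq1$,
$$
\|L(\cdot+y)-L\|_1\lesssim|y|+\sum_{j\geq0}\min\{1,2^j|y|\}\,2^{-j\sigma}\lesssim|y|^\sigma\,.
$$

\smallskip
(b) Let $\K=\{\Delta\leq2\}$. Suppose that $gn_ta_h\notin\K$ for all small $h$. A unimodular lattice has at most one pair of primitive vectors of length less than $1$. So a single non-zero vector $(v_1,v_2)\in\Z^2g$ stays short as $h\to0$, and this forces $v_1t+v_2=0$. Hence, for all but countably many $t\in(0,1)$, there are arbitrarily short intervals $J=[t,t+h]$ with $g_J\in\K$.

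For such $J$ we apply Lemma~\ref{lem:every}, with $n=0$, to the function $f_J=X_{g_J}+u_J$. The density of $\mu[f_J]$ has support in a fixed bounded interval and has uniformly bounded $L^p$ norm. By H\"older's inequality it is positive on a set of measure at least some $c>0$. After rescaling, the set $\{L>0\}$ has measure at least $ch^\kappa$ within distance $Ch^\kappa$ of $f(t)$. Thus $f(t)$ is not a density point of $\{L=0\}$. This holds for all but countably many points of $f([0,1])$, and (b) follows from the Lebesgue density theorem.

\smallskip
(c) Recall that $1-\kappa=k/2$. Let $N_n(y)$ be the number of $J\in\J_n$ with $y\in f(J)$. By \eqref{eq:Lp},
$$
\int_\R N_n(y)\,dy=\sum_{J\in\J_n}\osc_Jf\lesssim2^{n(1-\kappa)}\,.
$$
By the Borel--Cantelli lemma, for almost every $y$ we have $N_n(y)\leq n^22^{n(1-\kappa)}$ for all large $n$. So the upper box dimension of the level set is at most $1-\kappa$.

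For the lower bound let $\ell_y$ be the conditional law of $t\in[0,1]$ given $f(t)=y$. For $\mu[f]$-almost every $y$ it is carried by the level set, and for every dyadic interval $J$, with left endpoint $x_J$,
\begin{equation}\label{eq:cond}
\ell_y(J)=\frac{|J|^{1-\kappa}}{L(y)}\,L_J\Big(\frac{y-f(x_J)}{|J|^\kappa}\Big)\,.
\end{equation}
Fix $\eps>0$, and let $J_n(t)\in\J_n$ contain $t$. By \eqref{eq:cond}, the set of $t$ for which
$$
L(f(t))\,\ell_{f(t)}(J_n(t))>2^{-n(1-\kappa-\eps)}
$$
has measure
$$
\sum_{J\in\J_n}|J|\int_{\{L_J>2^{n\eps}\}}L_J\leq\sum_{J\in\J_n}|J|\,\|L_J\|_p\,2^{-n\eps(1-1/p)}\lesssim2^{-n\eps(1-1/p)}\,.
$$
Here we used H\"older's inequality, the bound $\lambda\{L_J>2^{n\eps}\}\leq2^{-n\eps}$, and \eqref{eq:Lp}. These measures are summable in $n$. Hence, for $\mu[f]$-almost every $y$ and $\ell_y$-almost every $t$,
$$
\liminf_{n\to\infty}\frac{-\log\ell_y(J_n(t))}n\geq1-\kappa\,.
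$$
By the mass distribution principle the level set has Hausdorff dimension at least $1-\kappa$. By (b), this holds for Lebesgue almost every $y\in f([0,1])$. Both theorems are proved.
\end{proof}

\end{document}
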